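\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thmnum}{Theorem}
\newtheorem{lmm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}[lmm]{Definition}

\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\bP{\mathbf P}\def\bX{\mathbf X}\def\m{\mathbf m}\def\E{\mathbf e}
\def\hb{\hbar}\def\wh{\widehat}\def\pa{\partial}
\def\ev{\mathrm{ev}}\def\vir{\mathrm{vir}}\def\pr{\mathrm{pr}}\def\nd{\mathrm d}
\def\Aut{\mathrm{Aut}}\def\End{\mathrm{End}}\def\Hilb{\mathrm{Hilb}}
\def\lr#1{\langle#1\rangle}

\begin{document}

\title{Integral Coordinates for the Quantum Cohomology\\ of Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
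\maketitle

\begin{abstract}
We show that the big quantum connection of every smooth complex projective variety is defined over~$\Z$. After a change of variables and a change of frame, its matrices are power series with integer coefficients in the Novikov and bulk variables, with no factorials in the denominators. No positivity is assumed and no prime is inverted. The new variables are the parameters of an integer-valued count of rational curves with unordered marked points. The change of variables is a mirror map, which we obtain from a wall-crossing formula between these counts and Gromov-Witten invariants.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

When a variety $X$ has a known mirror family, its quantum cohomology comes with two systems of coordinates. The flat coordinates appear in the definition of the quantum product. The other coordinates are the coefficients of the equations of the mirror, and in many examples the Gauss-Manin connection has integer coefficients in them. Zinger~\cite{Zi} showed that the three-point stable quotients invariants of Calabi-Yau complete intersections are integers and that they differ from the Gromov-Witten invariants by the mirror transformation. He interpreted the mirror map as a comparison between two ways of counting curves on~$X$. This suggests that coordinates with good arithmetic properties should exist even if no mirror is known, and that they should come from a different count of curves. We construct such a count, and such coordinates on the whole even cohomology, for every smooth projective variety.

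\subsection{Denominators in quantum cohomology}

Let $X$ be a smooth connected complex projective variety and $H=H^{\rm even}(X;\Q)$. Denote by $H_\Z\subset H$ the image of the integral cohomology and by $(\cdot,\cdot)$ the Poincar\'e pairing. If $\phi\in H^{2i}(X;\Q)$, we write $|\phi|=i$. The \textsf{big quantum product} is given by
\begin{equation}\label{star_e}
(\phi\star_\tau\phi',\phi'')=\sum_\beta\sum_{m=0}^\infty\frac{Q^\beta}{m!}
\lr{\phi,\phi',\phi'',\tau,\ldots,\tau}_{0,m+3,\beta}\,,
\end{equation}
where $\tau\in H$ is a formal parameter and $\beta$ runs over the effective curve classes. There are two sources of denominators in~\eqref{star_e}.

The first is the factor $m!$, which is present for the simplest targets. For $\P^2$ and $\tau=t\cdot{\rm pt}$, the series $({\rm pt}\star_\tau{\rm pt},{\rm pt})$ has coefficients $N_d/(3d-4)!$, where $N_d$ is the number of rational curves of degree~$d$ through $3d-1$ points. In the directions of divisors, the factorials can be removed by exponentiating the coordinates. This relies on the divisor equation, which has no analogue for classes of higher degree.

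The second is the invariants themselves. They are integers if $X$ is semi-positive \cite{RT,MS}, but not in general. For example, let $X$ be the projective completion of $\cO(-1)^{\oplus4}\to\P^2$, let $h$ be the pullback of the hyperplane class, and let $\beta$ be the class of a conic in the zero section. By Grothendieck-Riemann-Roch, the obstruction bundle is the sum of four copies of a line bundle with first Chern class $-\nu/2$, where $\nu$ is the divisor of conics tangent to a line. There are two conics through a point and tangent to four lines, so $\lr{h,h,h^2}_{0,3,\beta}=4\cdot2/16=1/2$.

\subsection{Integral coordinates}

A single change of variables removes both kinds of denominators. Let $\phi_1,\ldots,\phi_r$ be a homogeneous basis of~$H_\Z$ with $\phi_1=1$. Let $t=(t_1,\ldots,t_r)$ be formal variables and $\pa_c=\pa/\pa t_c$. The \textsf{Euler field} at $\tau=\sum\tau_a\phi_a$ is
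$$\mathsf E(\tau)=c_1(X)+\sum_a(1-|\phi_a|)\tau_a\phi_a\,.$$

\begin{thmnum}\label{ring_thm}
Let $X$ be a smooth projective variety such that $H^*(X;\Z)$ is torsion-free. There is a power series $\tau\in H[[Q,t]]$ with $\tau\equiv\sum t_c\phi_c$ modulo $(Q)+(t)^2$ such that
$$\pa_a\tau\star_\tau\pa_b\tau=\sum_{c=1}^rC_{ab}^c\,\pa_c\tau
\qquad\hbox{with}\qquad C_{ab}^c\in\Z[[Q,t_1,\ldots,t_r]].$$
The unit and the Euler field also have coefficients in $\Z[[Q,t]]$ in the basis $\{\pa_c\tau\}$. For an arbitrary smooth projective variety, the same holds after inverting the order of the torsion of $H^*(X;\Z)$.
\end{thmnum}

Thus the formal manifold $H$, with the quantum product on its tangent bundle, has a smooth model over $\Z[[Q]]$. Integrality of the individual invariants gives only a model over a ring of divided powers, so Theorem~\ref{ring_thm} is not a consequence of it even for Fano and Calabi-Yau varieties.

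Theorem~\ref{main_thm} in Section~\ref{main_sec} extends this statement to the quantum connection and its pairing. It holds over~$\Z$ with no assumption on the torsion. In particular, the big quantum connection has a reduction modulo every prime~$p$ over a power series ring in~$t$, and its matrices converge on the whole $p$-adic open unit polydisc. In the flat coordinates this fails already for~$\P^1$, where $h\star_{th}h=Qe^t$.

Our coordinates depend on a projective embedding of~$X$ and on representatives of cohomology classes. We make no claim that they are unique or that the resulting power series are algebraic.

\subsection{Other curve counts}

For projective spaces and toric varieties, coordinates on the big quantum cohomology are provided by the coefficients of the mirror superpotential \cite{Ba,Ir2}. For GIT quotients of affine complete intersections, the comparison in~\cite{Zi} has become the quasimap wall-crossing formula \cite{CK,Zh}, and big $I$-functions are constructed in~\cite{CK2}. These results depend on a special presentation of~$X$. Integrality theorems for mirror maps, such as~\cite{KR}, concern the directions of divisors. The lattice in Theorem~\ref{main_thm} is a lattice in the vector bundle. It is different from the $\wh\Gamma$-lattice of flat sections in~\cite{Ir}.

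Integer-valued invariants of general symplectic manifolds were proposed by Fukaya and Ono~\cite{FO}, studied by Parker~\cite{Pa}, and constructed by Bai and Xu~\cite{BX}; see also~\cite{BX2}. Bai and Xu raise the questions of an algebro-geometric interpretation of their classes and of their relation with the rational invariants. We follow the idea of~\cite{FO} of retaining only the closure of the locus without automorphisms. We implement it with Nakamura's equivariant Hilbert schemes~\cite{Na} in place of perturbations. We expect our counts to agree with counts defined by the method of~\cite{BX}, but we neither prove nor use this.

Removing factorials by taking the quotient by permutations of the marked points is the idea behind Givental's permutation-equivariant quantum $K$-theory~\cite{Gi2}. The Riemann-Roch formula of~\cite{GT} relates $K$-theoretic invariants to cohomological ones, but it does not preserve the grading and leads to difference equations. The degeneration in Section~\ref{scaled_sec} is a version of the moduli space of scaled curves in Woodward's adiabatic limit theorem~\cite{Wo}. Here we use the scale to determine which automorphisms are removed.

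\subsection{Outline of the paper}

Theorems~\ref{ring_thm} and~\ref{main_thm} follow from the mirror formulas of Theorem~\ref{mirror_thm}; we deduce them in Section~\ref{main_sec}. Section~\ref{cluster_sec} describes a modification of a Deligne-Mumford stack that removes a chosen subgroup of its inertia. Virtual classes and topological Euler classes both extend to this modification. If all of the inertia is removed, the result is an algebraic space, and these classes are integral. In Section~\ref{inv_sec}, we apply this to spaces of parametrized rational curves with unordered marked points.

Section~\ref{scaled_sec} constructs a degeneration of these spaces, together with a subgroup of the inertia of the total space. This subgroup is the full inertia on the general fiber. On the special fiber, it acts only on certain rational tails, and the rest of the curve is counted by the usual Gromov-Witten theory. In Section~\ref{proof_sec}, we sum the contributions of the tails to obtain the mirror map.

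\section{Main theorem}
\label{main_sec}

We state the main theorem in Section~\ref{conn_subs} and the mirror formulas in Section~\ref{mirror_subs}. Section~\ref{deduce_subs} deduces the former from the latter.

\subsection{The quantum connection}
\label{conn_subs}

Let $H_U\subset H_\Z$ be the image of the complex cobordism $MU^{\rm even}(X)$. The differentials in the Atiyah-Hirzebruch spectral sequence are torsion. Thus $H_U$ has finite index in~$H_\Z$, and every prime dividing this index divides the order of the torsion of $H^*(X;\Z)$. Fix a homogeneous basis $\gamma_1,\ldots,\gamma_r$ of~$H_U$. Let
$$R_\Z=\Z[\hb][[Q,t]],\qquad R_\Q=\Q[\hb][[Q,t]].$$
We assign degrees $1$, $c_1(X)\cdot\beta$, and $1-|\gamma_c|$ to $\hb$, $Q^\beta$, and $t_c$, respectively. For a divisor class~$D$, let $\theta_D$ be the derivation given by $\theta_DQ^\beta=(D\cdot\beta)Q^\beta$.

If $\tau\in H[[Q,t]]$ has no constant term, the pullback by $\tau$ of the \textsf{quantum connection} is given by the following operators on $H\otimes R_\Q$:
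\begin{equation}\label{conn_e}
\begin{gathered}
\nabla_c=\hb\pa_c+(\pa_c\tau)\star_\tau\,,\qquad
\nabla_D=\hb\theta_D+(D+\theta_D\tau)\star_\tau\,,\\
\nabla_\hb=\hb^2\pa_\hb-\mathsf E(\tau)\star_\tau+\hb\mu\,.
\end{gathered}
\end{equation}
Here $\mu(\phi)=|\phi|\phi$; we omit the usual scalar shift by $\dim X/2$. The associated pairing is
$$\lr{f,g}=\big(f(\hb),g(-\hb)\big).$$

\begin{thmnum}\label{main_thm}
Let $X$ be a smooth projective variety. There exist $\tau\in H[[Q,t]]$ and $\varepsilon_1,\ldots,\varepsilon_r\in H\otimes R_\Q$, homogeneous of degrees $1$ and $|\phi_1|,\ldots,|\phi_r|$, with
$$\tau\equiv\sum_ct_c\gamma_c\mod(Q)+(t)^2,\qquad\varepsilon_a\equiv\phi_a\mod(Q,t),$$
such that the lattice $\cL=\bigoplus_aR_\Z\,\varepsilon_a$ has the following properties.
\begin{enumerate}[label=(\arabic*)]
\item It is preserved by all the operators in~\eqref{conn_e}.
\item The matrix $(\lr{\varepsilon_a,\varepsilon_b})$ lies in ${\rm GL}_r(R_\Z)$.
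\end{enumerate}
\end{thmnum}

\subsection{Mirror formulas}
\label{mirror_subs}

Givental's $J$-function and the fundamental solution are
$$J(\tau,\hb)=1+\frac\tau\hb+\sum_{\beta,m}\frac{Q^\beta}{m!}\,
\ev_{\bullet*}\bigg[\frac{\ev_1^*\tau\cdots\ev_m^*\tau}{\hb(\hb-\psi_\bullet)}\bigg],
\qquad S(\tau,\hb)\phi=\hb\,\pa_\phi J(\tau,\hb).$$
The pushforward is taken from the virtual class of $\overline\cM_{0,m+1}(X,\beta)$, the last marked point is denoted by~$\bullet$, and $\pa_\phi$ is the derivative in $\tau$ in the direction~$\phi$. The following identities are standard~\cite{Gi}:
\begin{equation}\label{S_e}
\hb\pa_\phi\circ S=S\circ(\hb\pa_\phi+\phi\star_\tau),\qquad
(\hb\theta_D+D)(S\phi)=\hb\pa_D(S\phi),\qquad
\lr{S\phi,S\phi'}=(\phi,\phi').
\end{equation}

For each $k\in\Z^+$, we define in Section~\ref{inv_sec} generating functions
\begin{equation}\label{Z_e}
Z_{ab},~Z_{ab;D},~Z_{ab;c}\in R_\Z/(\hb^{k+1})
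\end{equation}
for integer-valued counts of parametrized rational curves. The first is a two-point function. The other two carry an additional divisor class on the moduli space.

\begin{thmnum}\label{mirror_thm}
There exist $\kappa(z)\in H[z][[Q,t]]$ and $\rho(z)\in\End(H)[z][[Q,t]]$ with the following properties. They are homogeneous of degrees $1$ and $0$, where $\deg z=1$, and
$$\kappa\equiv\sum_ct_c\gamma_c\mod(Q)+(t)^2,\qquad\rho\equiv{\rm id}\mod(Q,t).$$
If $I_a=S(\kappa(\hb),\hb)\,\rho(\hb)\phi_a$, then the series
\begin{equation}\label{mirror_e}
\lr{I_a,I_b},\qquad\lr{(\hb\theta_D+D)I_a,I_b},\qquad\lr{\hb\,t_c\pa_cI_a,I_b}
\end{equation}
lie in $R_\Q$ and are congruent modulo $\hb^{k+1}$ to $Z_{ab}$, $Z_{ab;D}$, and $Z_{ab;c}$, respectively, for every~$k$. In particular, they lie in~$R_\Z$.
\end{thmnum}

The series $\kappa$ and $\rho$ are given by the integrals over spaces of rational tails in~\eqref{kappa_e}.

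\subsection{Proofs of Theorems~\ref{ring_thm} and~\ref{main_thm}}
\label{deduce_subs}

Let $\tau=\kappa(0)$ and write $\kappa(\hb)=\tau+\hb\sum w_b\phi_b$. The series $w_b$ lie in the ideal $(Q,t)$ of~$R_\Q$. Define
$$\varepsilon_a=S(\tau,\hb)^{-1}I_a\,.$$
This is homogeneous of degree $|\phi_a|$ and congruent to $\phi_a$ modulo $(Q,t)$. By Taylor's formula,
$$S(\kappa(\hb),\hb)\phi=\sum_{n_1,\ldots,n_r\ge0}\prod_b\frac{w_b^{n_b}}{n_b!}\cdot
\bigg(\prod_b(\hb\pa_{\phi_b})^{n_b}S\phi\bigg)(\tau,\hb).$$
By the first identity in~\eqref{S_e}, each summand lies in $S(\tau,\hb)(H\otimes R_\Q)$. Thus $\varepsilon_a\in H\otimes R_\Q$.

By~\eqref{S_e} and the chain rule, $S(\tau,\hb)$ intertwines $\nabla_c$ with $\hb\pa_c$ and $\nabla_D$ with $\hb\theta_D+D$, and it preserves the pairing. The three series in~\eqref{mirror_e} therefore equal
$$\lr{\varepsilon_a,\varepsilon_b},\qquad\lr{\nabla_D\varepsilon_a,\varepsilon_b},\qquad
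t_c\lr{\nabla_c\varepsilon_a,\varepsilon_b}.$$
By Theorem~\ref{mirror_thm}, they lie in~$R_\Z$, and hence so does $\lr{\nabla_c\varepsilon_a,\varepsilon_b}$. The first matrix is congruent modulo $(Q,t)$ to the matrix of the Poincar\'e pairing on~$H_\Z$, which is unimodular. This proves~(2). It follows that $\nabla_c$ and $\nabla_D$ preserve~$\cL$.

Let $\mathcal E=\theta_{c_1(X)}+\sum(1-|\gamma_c|)t_c\pa_c$ and ${\rm Gr}=\hb\pa_\hb+\mathcal E+\mu$. Since ${\rm Gr}\,\varepsilon_a=|\phi_a|\varepsilon_a$, the operator ${\rm Gr}$ preserves~$\cL$. Since $\tau$ has degree~1, we have $\mathsf E(\tau)=c_1(X)+\mathcal E\tau$. Thus
$$\nabla_\hb=\hb\,{\rm Gr}-\nabla_{c_1(X)}-\sum_c(1-|\gamma_c|)\,t_c\nabla_c$$
preserves $\cL$ as well. This proves Theorem~\ref{main_thm}.

Let $e$ be the order of the torsion of $H^*(X;\Z)$ and $\Lambda=\Z[1/e][[Q,t]]$. Let $\bar\cL$ be the $\Lambda$-span of the elements $\bar\varepsilon_a=\varepsilon_a|_{\hb=0}$. By Theorem~\ref{main_thm}, it is preserved by multiplication by $\pa_c\tau$ and by~$\mathsf E(\tau)$. The elements $\pa_c\tau\star_\tau\bar\varepsilon_1$ lie in $\bar\cL$ and reduce to the basis $\{\gamma_c\}$ of $H_\Z[1/e]$, so they form a basis of~$\bar\cL$. Since $\bar\varepsilon_1\equiv1$ is invertible,
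$$\bigoplus_c\Lambda\,\pa_c\tau=\bar\varepsilon_1^{\,-1}\star_\tau\bar\cL\,.$$
This module contains~1 and is preserved by multiplication by $\pa_c\tau$ and by~$\mathsf E(\tau)$. A linear change of the variables $t_c$ over $\Z[1/e]$ now gives Theorem~\ref{ring_thm}.

\section{Clusters}
\label{cluster_sec}

This section contains the general constructions used in the rest of the paper. A \textsf{stack} means a separated Deligne-Mumford stack of finite type over~$\C$, and $|W|$ denotes the coarse space of~$W$. Topological notions refer to the analytic topology. Chow groups and cohomology of stacks have rational coefficients. On algebraic spaces, all the classes below are defined with integer coefficients.

\subsection{Spaces of clusters}

Let a finite group $G$ act on a reduced affine scheme~$U$, freely on a dense open subset. A \textsf{cluster} is an invariant finite subscheme whose coordinate ring is the regular representation of~$G$. It is supported on a single orbit. Let $\Hilb^G(U)$ be the closure of the locus of free orbits in the Hilbert scheme of clusters. This is a reduced scheme, projective and birational over~$U/G$.

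\begin{dfn}\label{pair_dfn}
A \textsf{split pair} $(W,K)$ consists of a reduced equidimensional stack~$W$ and an open and closed subgroup $K$ of its inertia stack, trivial over a dense open substack, which satisfy the following condition. Every closed point $w$ has an \'etale chart~$U$, with an action of $\Aut(w)$, that admits a $K_w$-equivariant \'etale morphism
\begin{equation}\label{chart_e}
U\longrightarrow B\times V,\qquad w\longmapsto(b,0).
\end{equation}
Here $K_w$ acts trivially on the reduced scheme~$B$ and linearly on the vector space~$V$.
\end{dfn}

For example, a smooth equidimensional stack with trivial generic stabilizers forms a split pair with its full inertia.

By Rydh's theorem \cite[Appendix]{ATW}, an open and closed subgroup $K$ of the inertia is the relative inertia of a unique partial coarsening $W\to W'$. \'Etale locally on~$|W|$, this morphism is
$$[U/\Aut(w)]\longrightarrow\big[(U/K_w)\big/(\Aut(w)/K_w)\big].$$
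The clusters for $K_w$ are closed substacks of its fibers. The schemes $\Hilb^{K_w}(U)$ are therefore charts of a stack $\wh W$, the closure of the locus where $K$ is trivial in the relative Hilbert space of $W\to W'$. The morphism $\wh W\to W'$ is representable, proper, and birational. If $K$ is the full inertia, $\wh W$ is an algebraic space. If $K$ is trivial, $\wh W=W$.

By Luna's fundamental lemma, after shrinking $U$ the morphism~\eqref{chart_e} is the pullback of an \'etale morphism $U/K_w\to B\times V/K_w$. Thus
\begin{equation}\label{hatchart_e}
\wh W\ \hbox{ is \'etale locally isomorphic to }\ B\times\Hilb^{K_w}(V).
\end{equation}
The construction also commutes with products. Indeed, the product of clusters defines a proper monomorphism from $\Hilb^{G_1}(V_1)\times\Hilb^{G_2}(V_2)$ to the Hilbert scheme of clusters in $V_1\oplus V_2$. Its source is reduced and its image is the closure of the free orbits.

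Denote the universal cluster by
\begin{equation}\label{family_e}
\wh W\stackrel p\longleftarrow Z\stackrel q\longrightarrow W.
\end{equation}
The functor $p_*$ takes invariants. It is exact and commutes with base change, and $p_*\cO_Z=\cO_{\wh W}$. For a vector bundle $E$ on~$W$, the sheaf $\wh E=p_*q^*E$ is a vector bundle of the same rank, since $(\C[G]\otimes E_w)^G$ has dimension $\dim E_w$.

\subsection{Virtual classes}

An \textsf{obstruction bundle} for a closed substack $M\subset W$ with ideal~$\mathcal I$ is a vector bundle $E$ on~$M$ with a surjection $E^*\to\mathcal I/\mathcal I^2$. It embeds the normal cone in~$E$. Specialization to the normal cone, followed by intersection with the zero section, defines a virtual pullback~$i_E^!$. This operation commutes with proper pushforward, flat pullback, and Gysin maps.

Suppose $M\subset M'\subset W$, and let $E'$, $E$, and $E''$ be obstruction bundles for $M\subset M'$, $M\subset W$, and $M'\subset W$. If there is an exact sequence $0\to E'\to E\to E''|_M\to0$ compatible with the maps of conormal sheaves, then
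\begin{equation}\label{comp_e}
i_E^!=i_{E'}^!\circ i_{E''}^!\,.
\end{equation}
For these properties, see \cite{KKP} and \cite[Section~4]{Ma}; the formulation in terms of conormal sheaves is that of~\cite{St}.

Let $(W,K)$ be a split pair and $M\subset W$ a closed substack with an obstruction bundle~$E$. Denote by $\wh M\subset\wh W$ the closed substack of clusters contained in~$M$ and by $\mathcal J$ its ideal. There is a proper morphism $\wh M\to|M|$, and the bundle $\wh E$ is defined on~$\wh M$. Since $\mathcal I\cO_Z\subset\mathcal J\cO_Z$ and $p$ is flat, there is a map $q^*E^*\to p^*(\mathcal J/\mathcal J^2)$ over~$\wh M$. By the projection formula, it corresponds to a map
$$\wh E^*\longrightarrow\mathcal J/\mathcal J^2.$$
This map is surjective: locally $E$ extends to~$W$, $M$ is the zero scheme of a section~$s$, and $\wh M$ is the zero scheme of~$p_*q^*s$. We define
$$[\wh M]^\vir=i_{\wh E}^![\wh W].$$
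If $K$ is trivial, this is the usual class $[M]^\vir=i^!_E[W]$.

We will need these classes for fiber products. Let $\bX\subset\bP$ be a closed embedding of smooth varieties with normal bundle~$N$, and let $\Delta$ be the diagonal of~$\bX$. Let $W_0$ be a smooth equidimensional stack, $(W_1,K)$ a split pair, and $\ev_i:W_i\to\bP$ morphisms. Assume that the charts~\eqref{chart_e} of $W_1$ can be chosen with $B=B'\times\bP$, so that $\ev_1$ is the projection. Let $M_i\subset\ev_i^{-1}(\bX)$ be closed substacks, with obstruction bundles $E_i$ for $M_i\subset W_i$. Assume that maps $E_i\to\ev_i^*N$ compatible with the conormal sheaves are given and that the map for $i=1$ is surjective.

\begin{lmm}\label{glue_lmm}
Let $W=W_0\times_\bP W_1$, with the subgroup $K$ from the second factor. Let $M=M_0\times_\bX M_1$, with the obstruction bundle $E=E_0\times_NE_1$. Then $\wh W=W_0\times_\bP\wh W_1$ and
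$$[\wh M]^\vir=\Delta^!\big([M_0]^\vir\times[\wh M_1]^\vir\big).$$
\end{lmm}

\begin{proof}
The first claim follows from~\eqref{hatchart_e}, which also shows that $\wh W_1\to\bP$ is flat. Let $E'$ be the kernel of $E_1\to\ev_1^*N$. By~\eqref{comp_e} for $\wh M_1\subset\wh W_1|_\bX\subset\wh W_1$,
$$[\wh M_1]^\vir=i^!_{\wh{E'}}\big[\wh W_1|_\bX\big].$$
We next apply~\eqref{comp_e} to $\wh M\subset M_0\times_\bX\wh W_1|_\bX\subset\wh W$ and the sequence $0\to\wh{E'}\to\wh E\to E_0\to0$. The class $i_{E_0}^![\wh W]$ is the flat pullback of $[M_0]^\vir$, which equals $\Delta^!([M_0]^\vir\times[\wh W_1|_\bX])$. The claim follows, since $i^!_{\wh{E'}}$ commutes with~$\Delta^!$.
\end{proof}

\subsection{Euler classes}

Classes that are not algebraic will be represented by sections of topological vector bundles. Since clusters need not be reduced, the operation $p_*q^*$ does not apply to such bundles directly. We get around this by approximation.

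An \textsf{Euler datum} on a stack $M$ consists of
\begin{itemize}
\item an algebraic vector bundle $\cW$ on $M$ with a continuous Hermitian metric;
\item an open subset $O\subset M$ and a continuous complex subbundle $F\subset\cW|_O$;
\item a continuous section $s$ of $F$ whose norm is a proper function on~$|O|$.
\end{itemize}
Euler data have external direct sums and can be pulled back by proper morphisms.

A \textsf{family of clusters in $M$} over a stack $T$ is a diagram $T\leftarrow Z\to M$ whose first arrow is a base change of a morphism $p$ as in~\eqref{family_e}. The morphism $Z\to|M|$ then factors through~$T$. We require $T\to|M|$ to be proper.

\begin{lmm}\label{euler_lmm}
An Euler datum on $M$ and a family of clusters in $M$ over $T$ determine a compactly supported class $\wh\E\in H_c^{2\,{\rm rk}F}(T)$, which is integral if $T$ is an algebraic space. It has the following properties.
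\begin{enumerate}[label=(\arabic*)]
\item It is compatible with proper base change in~$T$. If $Z\to M$ factors through a proper morphism $M'\to M$, it equals the class determined by the pullback of the datum to~$M'$.
\item For an external direct sum of data and a product of families, it is the product of the classes.
\item If $Z=T$, it is the Euler class of the pullback of $F$, localized by~$s$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\cA(\cW)$ be the sheaf on $|M|$ obtained by pushing forward the holomorphic sections of~$\cW$ and tensoring, over the holomorphic functions on~$|M|$, with the continuous functions on~$|M|$. A section $b$ of $\cA(\cW)$ is locally a finite sum $\sum f_i\otimes b_i$. It determines a continuous section $b^\circ=\sum f_ib_i$ of~$\cW$. It also determines a continuous section $\wh b=\sum f_i\,p_*q^*b_i$ of the bundle $\wh\cW=p_*q^*\cW$ over~$T$. In the same way, a section $a$ of $\cA(\End\,\cW)$ determines endomorphisms $a^\circ$ of~$\cW$ and $\wh a$ of~$\wh\cW$.

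Let $\Pi$ be the orthogonal projection to~$F$. Call a pair $(a,b)$ of such sections over $|O|$ \textsf{admissible} if
$$\|a^\circ-\Pi\|\le1/10\qquad\hbox{and}\qquad\|b^\circ-s\|\ \hbox{is bounded}.$$
A vector in a fiber which is invariant under the stabilizer extends to a local holomorphic section. A partition of unity on $|O|$ thus shows that admissible pairs exist. They form a convex set.

For an endomorphism $\alpha$ with no eigenvalue on the circle $|\lambda-1|=1/2$, let $\Pi(\alpha)$ be the spectral projection for the eigenvalues inside this circle. If $(a,b)$ is admissible, the resolvent formula shows that $\Pi(a^\circ)$ is defined and that $\|\Pi(a^\circ)-\Pi\|\le1/4$. In particular, $\Pi(a^\circ)$ has the same rank as~$F$.

Consider the cluster $[Z_0/G]$ over a point of~$T$ whose image $x\in|M|$ lies in~$|O|$. Replacing the functions $f_i$ by the constants $f_i(x)$, we obtain from $a$ an equivariant endomorphism $\alpha$ of the $\cO_{Z_0}$-module $q^*\cW$. Its restriction to the invariants is the value of~$\wh a$, and its reduction modulo the nilradical is~$a^\circ(x)$. Thus the eigenvalues of $\alpha$ are those of~$a^\circ(x)$, and the image of $\Pi(\alpha)$ is an equivariant locally free $\cO_{Z_0}$-module of rank ${\rm rk}\,F$. It follows that the image $\wh F$ of $\Pi(\wh a)$ is a continuous vector bundle of the same rank as~$F$ over the preimage of $|O|$ in~$T$.

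If the section $\Pi(\wh a)\wh b$ of $\wh F$ vanishes at this cluster, then $\Pi(a^\circ)b^\circ$ vanishes at~$x$. In this case,
$$\|s\|\le\big\|(\Pi-\Pi(a^\circ))s\big\|+\big\|\Pi(a^\circ)(s-b^\circ)\big\|
\le\tfrac14\|s\|+\tfrac54\|s-b^\circ\|$$
at~$x$. Thus $\|s\|$ is bounded on the zero set of $\Pi(\wh a)\wh b$, and this zero set is compact. Let $\wh\E$ be the Euler class of $\wh F$ localized by this section.

The bound is uniform along a segment of admissible pairs, so $\wh\E$ does not depend on~$(a,b)$. Proper pullbacks and direct sums of admissible pairs are admissible, which gives (1) and~(2). The segment from $(a^\circ,b^\circ)$ to $(\Pi,s)$ gives~(3).
\end{proof}

\section{Integer-valued invariants}
\label{inv_sec}

We now define the generating functions~\eqref{Z_e}. Fix an embedding of $X$ in a projective space~$P$, with normal bundle~$N$.

\subsection{Graph spaces with unordered points}

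By the geometric description of complex cobordism~\cite{Qu}, for $n$ large each $\gamma_c$ is Poincar\'e dual to the image in $X$ of the class of a compact submanifold of $X\times\C^n$ with a complex normal bundle. Identify a tubular neighborhood $O_c\subset X\times\C^n$ with this normal bundle. Let $F_c\to O_c$ be the pullback of the normal bundle and $s_c$ its tautological section. The localized Euler class of $(F_c,s_c)$ integrates over $\C^n$ to~$\gamma_c$. An embedding of the normal bundle in a trivial bundle gives an embedding $F_c\subset O_c\times\C^{n'}$ for which $\|s_c\|$ is proper.

Fix $k\in\Z^+$ and let $C=\P(\cO\oplus\cO(1))\to\P^k$. This is a finite-dimensional approximation to the Borel construction for the action of $\C^*$ on~$\P^1$. We identify $H^*(\P^k;\Z)$ with $\Z[\hb]/(\hb^{k+1})$. Let $TC$ be the vertical tangent bundle. Denote by $0$ and $\infty$ the two standard sections, on which $c_1(TC)$ restricts to $\hb$ and~$-\hb$, respectively.

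Let $I$ be a finite set, $d\in\Z^{\ge0}$, and $\m=(m_1,\ldots,m_r)\in(\Z^{\ge0})^r$. Denote by $Y_I(d,\m)$ the stack of genus~0 stable maps $f:\Sigma\to C\times P$ to the fibers over~$\P^k$, of degree $(1,d)$, with the following marked points:
\begin{itemize}
\item one point for each element of~$I$;
\item for each $c$, an \emph{unordered} set of $m_c$ points \textsf{of color}~$c$, each carrying a vector in~$\C^n$.
\end{itemize}
This is the quotient by $\prod\mathbb S_{m_c}$ of the product of the usual graph space with~$\C^{n|\m|}$, where $|\m|=\sum m_c$. Since $\P^1\times P$ is convex, it is smooth, and the smoothing parameters of the nodes are part of a coordinate system at every point~\cite{FP}.

The component of $\Sigma$ that maps isomorphically to a fiber of $C$ is the \textsf{main component}. Every automorphism is the identity on it. In particular, the generic stabilizer of $Y_I(d,\m)$ is trivial.

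Let $M_I(d,\m)\subset Y_I(d,\m)$ be the closed substack of maps to $C\times X$. It has the obstruction bundle $E=\pi_*f^*N$, where $\pi$ is the universal curve. The complex $\pi_*f^*TP\to E$ represents $R\pi_*f^*TX$, and $i_E^![Y_I(d,\m)]$ is the usual virtual class \cite{Be,KKP}. The curve class $\beta$, and thus the monomial~$Q^\beta$, is a locally constant function on $M_I(d,\m)$.

Each colored point determines a point of $X\times\C^n$. Let $O\subset M_I(d,\m)$ be the open set where every point of color~$c$ maps to~$O_c$, for all~$c$. Summing $\C^{n'}$, $F_c$, and $s_c$ over the colored points, we obtain an Euler datum $(\cW,O,F,s)$ on $M_I(d,\m)$.

\subsection{Generating functions}

Let $M=M_{\{1,2\}}(d,\m)$. We apply Section~\ref{cluster_sec} to $Y=Y_{\{1,2\}}(d,\m)$ with its full inertia. This gives an algebraic space~$\wh M$ and a class
$$\wh\E\cap[\wh M]^\vir\in H_*(\wh M;\Z).$$
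The evaluation maps $\ev_1,\ev_2:M\to C\times X$ and the projection $\varpi:M\to\P^k$ factor through~$|M|$, so they are defined on~$\wh M$.

For a divisor class $D$ and a color~$c$, define classes in $H^2(M)$ by
$$\Omega_D=\pi_*f^*\big([0]\cdot D\big),\qquad
\Omega_c=\sum_{y\text{ of color }c}\ev_y^*[0].$$
Both come from $H^2(|M|;\Z)$. The class $\Omega_c$ is pulled back from a divisor on the projective bundle ${\rm Sym}^{m_c}(C/\P^k)$. The class $\Omega_D$ is the first Chern class of the Deligne pairing of $f^*\cO(0)$ and $f^*\cO(D)$. To compute the fiber of this line bundle at a stable map, we may replace $\cO(0)$ by the isomorphic bundle $\cO(x)$, for a general point $x$ of the main component. The fiber is then $f^*\cO(D)|_x$, on which all automorphisms act trivially. Thus the Deligne pairing descends to~$|M|$.

We define
\begin{equation}\label{Zdfn_e}
Z_{ab}=\sum_{d,\m}t^\m\,\varpi_*\Big(Q^\beta\,
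\ev_1^*([0]\phi_a)\,\ev_2^*([\infty]\phi_b)\,\wh\E\cap[\wh M]^\vir\Big).
\end{equation}
The series $Z_{ab;D}$ and $Z_{ab;c}$ are defined by inserting the additional factors $\Omega_D$ and~$\Omega_c$, respectively. All three have coefficients in $H_*(\P^k;\Z)=\Z[\hb]/(\hb^{k+1})$.

\section{Scaled maps}
\label{scaled_sec}

In this section, we construct a degeneration of $Y=Y_I(d,\m)$ and extend the inertia of $Y$ to an open and closed subgroup over the total space. The variety~$X$ plays no role here.

\subsection{The degeneration}

Consider a point of $Y$ with domain~$\Sigma$. Its components $\Sigma_v$ form a tree rooted at the main component. Write $w\preceq v$ if $w$ lies on the path from the root to~$v$. For each $v$ other than the root, let $\zeta_v$ be the smoothing parameter of the node joining $\Sigma_v$ to its parent, and let
$$\xi_v=\prod_{w\preceq v,\ w\ne{\rm root}}\zeta_w\,.$$
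Let $u$ be the affine coordinate on~$\P^1$. Define $\cY\to Y\times\P^1$ in each chart as the closure of the graph of the rational functions $\xi_v/u$. This is the blowup of the product of the ideals $(\xi_v,u)$. At a nearby point, the list of these ideals is the same up to repetitions and unit ideals, so the local constructions glue. The morphism is an isomorphism away from $u=0$.

At a point of~$\cY$, we call a component $\Sigma_v$ other than the main one \textsf{high}, \textsf{level}, or \textsf{deep} if $\xi_v/u$ is infinite, finite and nonzero, or zero, respectively. We call the main component high. Since $\zeta_v$ vanishes at this point, every child of a level or deep component is deep. If $u\ne0$, all components other than the main one are deep.

The special fiber is built from the following spaces. Let $T_J(d,\m)$ be the stack of genus~0 degree~$d$ stable maps to $P$ with points marked by $J\sqcup\{\bullet\}$ and with colored points as before. It is nonempty if $d>0$ or $|J|+|\m|\ge2$. We root the domain at the component carrying~$\bullet$. Let $\xi'_v$ be the product of the smoothing parameters of the nodes between the root and~$v$, so that $\xi'_{\rm root}=1$. Let $L_\bullet$ be the cotangent line at~$\bullet$ and
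$$\cN=TC\otimes L_\bullet^*\longrightarrow C\times T_J(d,\m).$$
A local trivialization of $\cN$ gives a fiber coordinate $\sigma$ on $\P(\cN\oplus\cO)$. The space of \textsf{scaled tails}
$$A_J(d,\m)\longrightarrow\P(\cN\oplus\cO)$$
is the closure of the graph of the rational functions~$\sigma\xi'_v$. We call a component, including the root, high, level, or deep according to the value of~$\sigma\xi_v'$. The projection to $C$ and the evaluation at $\bullet$ define a morphism $\ev_\bullet:A_J(d,\m)\to C\times P$.

For $\ell\ge0$ and ordered decompositions
\begin{equation}\label{dec_e}
I=I_0\sqcup\ldots\sqcup I_\ell,\qquad d=d_0+\ldots+d_\ell,\qquad\m=\m_0+\ldots+\m_\ell,
\end{equation}
let $Y_0=Y_{I_0\sqcup\{\bullet_1,\ldots,\bullet_\ell\}}(d_0,\m_0)$, $A_j=A_{I_j}(d_j,\m_j)$, and
\begin{equation}\label{D_e}
\mathsf D=Y_0\times_{(C\times P)^\ell}\prod_{j=1}^\ell A_j\,.
\end{equation}

\begin{lmm}\label{fiber_lmm}
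Gluing defines finite morphisms $\iota:\mathsf D\to\cY$. They preserve the types of the components of the tails, and they make all components of the curve in $Y_0$ high. Furthermore,
$${\rm div}(u)=\sum\frac1{\ell!}\,\iota_*[\mathsf D]-[Y\times\infty],$$
where the sum is over all $\ell$ and all decompositions~\eqref{dec_e}.
\end{lmm}

\begin{proof}
Near $u=0$, a chart of $\cY$ is \'etale over the product of an affine space and a toric variety with characters $\xi_v$ and~$u$. Let $\delta_v$ and $\delta$ be the corresponding coordinates on the lattice of cocharacters, and set $\delta_{\rm root}=0$. The fan is obtained by cutting the cone
$$\delta\ge0,\qquad\delta_w\le\delta_v\quad\hbox{for }w\preceq v$$
by the hyperplanes $\delta_v=\delta$. The affine charts of the closure of the graph are generated by the monomials $\zeta_v$, $u$, and $(\xi_v/u)^{\pm1}$. Their exponents are basis vectors or differences of two basis vectors. Such a system of vectors is totally unimodular, so these charts are normal.

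Every cone of the fan is defined by inequalities between the coordinates and~$0$. Thus every ray is spanned by a vector with entries in~$\{0,1\}$. The rays with $\delta=1$ correspond to the sets $\{v_1,\ldots,v_\ell\}$ of pairwise incomparable vertices other than the root: $\delta_v=1$ if and only if $v\succeq v_j$ for some~$j$. The function $u$ vanishes to order~1 along each of the corresponding divisors.

The fan of such a divisor is the star of its ray. As coordinates on the quotient lattice, we take $\delta_v-\delta$ if $v\succeq v_j$ for some~$j$, and $\delta_v$ otherwise. In these coordinates, the star is a product. One factor is the orthant for the nodes that remain after the subtrees at $v_1,\ldots,v_\ell$ are removed. The factor for the $j$-th subtree is the cone of monotone functions $v\mapsto\delta_v-\delta$ on it, cut by the coordinate hyperplanes. This is the fan that defines~$A_j$, with
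$$\sigma=\xi_{v_j}/u,\qquad\sigma\xi_v'=\xi_v/u\,.$$
The locus $\zeta_{v_1}=\ldots=\zeta_{v_\ell}=0$ in the chart of $Y$ is the image of the usual gluing morphism. The divisor is therefore a chart of~\eqref{D_e}.

For these identifications to glue, $\xi_{v_j}/u$ must transform as a fiber coordinate on~$\cN$. Over $\zeta_w=0$, the universal curve is the union of two Cartier divisors: the part $\Sigma_w^+$ beyond the node and the part $\Sigma_w^-$ containing the main component. Let $\pr:\Sigma\to C$ be the projection. Its differential $\nd\pr$ is a section of $\omega_\pi\otimes\pr^*TC$ with divisor $\sum_w\Sigma_w^+$. This can be checked over a general point of $\zeta_w=0$, where the curve is given by $xy=\zeta_w$ and $\nd\pr=x\cdot\nd x/x$. Thus
\begin{equation}\label{form_e}
{\rm div}\big(\nd\pr/\xi_v\big)=\sum_{w\not\preceq v}\Sigma_w^+-\sum_{w\preceq v}\Sigma_w^-\,.
\end{equation}
The only polar divisor that meets $\Sigma_v^+$ is $\Sigma_v^-$, and it does so along the node~$\bullet$. The restriction of $\nd\pr/\xi_v$ to the tail $\Sigma_v^+$ is therefore a $TC$-valued section of the dualizing sheaf of the tail with a pole of order exactly~2 at~$\bullet$. Its leading coefficient is a generator $\lambda_v$ of~$\cN$. Multiplying $\xi_v$ by a unit divides $\lambda_v$ by the same unit. Thus $(\xi_v/u)\lambda_v$ is a well-defined point of $\P(\cN\oplus\cO)$, as required.

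This constructs~$\iota$. The factor $\ell!$ accounts for the orderings of $v_1,\ldots,v_\ell$.
\end{proof}

\subsection{Automorphisms}

For a point $y$ of $\cY$ or of $A_J(d,\m)$, let $K_y\subset\Aut(y)$ be the subgroup of automorphisms that are the identity on all high and level components. Over $u\ne0$, it is all of $\Aut(y)$.

\begin{lmm}\label{K_lmm}
The groups $K_y$ form an open and closed subgroup $K$ of the inertia stack.
\end{lmm}

\begin{proof}
We first show that an automorphism $g$ which is the identity on the high components lies in~$K_y$. A level component $\Sigma_v$ either has a high parent or is the root of a scaled tail. In both cases, $g$ preserves~$\Sigma_v$. For a point of~$\cY$, the form
$$\nd\pr/u=(\xi_v/u)\cdot(\nd\pr/\xi_v)$$
on $\Sigma_v$ is determined by the point and is thus preserved by~$g$. By~\eqref{form_e}, it is a nonzero 1-form with one double pole and no other pole. For a scaled tail, we use instead the 1-form with a double pole at $\bullet$ whose leading coefficient is the tautological point of~$\cN$; the same computation applies to it. Thus $g$ acts on $\Sigma_v$ by a translation. Since $g$ has finite order, this translation is trivial.

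Now let $g\in\Aut(y)$, and let $y'$ be a point of the chart near $y$ which is fixed by~$g$. We need to show that $g\in K_y$ if and only if $g\in K_{y'}$. Each component of the curve at $y'$ is obtained by smoothing a connected union of components of the curve at~$y$. Being high and being deep are both closed conditions.

Suppose $g\in K_y$. A high component at $y'$ comes from high components at~$y$, on which $g$ is the identity. At a general point of one of them, $g$ acts trivially on the base and on the vertical tangent line of the universal curve over the fixed locus of~$g$. Since $g$ has finite order, it is the identity near this point. Thus $g$ is the identity on the high components at~$y'$, and $g\in K_{y'}$ by the first paragraph.

Suppose $g\notin K_y$. Then $g$ moves a general point of a component that is not deep. It also moves the nearby points of the curve at~$y'$, and these lie on a component that is not deep. Thus $g\notin K_{y'}$.
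\end{proof}

\begin{lmm}\label{split_lmm}
The pairs $(\cY,K)$ and $(A_J(d,\m),K)$ are split. The charts~\eqref{chart_e} can be chosen so that
\begin{enumerate}[label=(\arabic*)]
\item for $\cY$, the map $u$ factors through~$B$;
\item for $A_J(d,\m)$, we have $B=B'\times(C\times P)$ and $\ev_\bullet$ is the projection;
\item each $\iota:\mathsf D\to\cY$ is locally the inclusion $B_1\times V\to B\times V$ for a component $B_1$ of $\{u=0\}$, and it identifies $K$ with the product of the groups $K$ of $A_1,\ldots,A_\ell$.
\end{enumerate}
\end{lmm}

\begin{proof}
The group $K$ is trivial on the dense open set where the domain is irreducible and not deep. At a point of $\cY$ with $u\ne0$, we take $B=\P^1\setminus0$ and let $V$ be the tangent space of~$Y$.

Let $y\in\cY$ be a point with $u=0$. Choose coordinates on~$Y$, including the functions~$\zeta_v$, such that the stabilizer permutes the lines $\C\zeta_v$ and acts linearly on the remaining coordinates. The point $y$ lies in the affine toric chart of the cone on which $\delta_v\le\delta$, $\delta_v=\delta$, or $\delta_v\ge\delta$ for $v$ high, level, or deep, respectively. For each deep~$v$, let
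$$\zeta'_v=\begin{cases}\zeta_v,&\hbox{if the parent of $v$ is deep};\\
\xi_v/u,&\hbox{otherwise}.\end{cases}$$
If $v$ is deep and its parent $w$ is not, the inequality $\delta_w\le\delta_v$ follows from $\delta_w\le\delta\le\delta_v$. The toric chart is therefore a product. One factor is an affine space with coordinates~$\zeta'_v$. The other is a toric variety $B$, whose characters are the Laurent monomials in $u$ and in the $\zeta_v$ for $v$ not deep.

If $v$ is not deep, $K_y$ is the identity on both branches of the corresponding node and thus fixes~$\zeta_v$. It follows that $K_y$ acts trivially on~$B$. It acts linearly on the space $V$ whose coordinates are the $\zeta'_v$ and the remaining coordinates of~$Y$. This proves~(1).

The same argument applies to $A_J(d,\m)$, with $\sigma\xi_v'$ in place of $\xi_v/u$. If the root is deep, $\sigma$ is a coordinate on~$V$. Otherwise, $K_y$ acts trivially on $L_\bullet$ and $1/\sigma$ is a function on~$B$. Since $H^1(\Sigma,f^*TP(-\bullet))=0$, the pullbacks of coordinates on $C\times P$ can be included among the remaining coordinates. They are invariant, so we can move them from $V$ to~$B$. This proves~(2).

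By the proof of Lemma~\ref{fiber_lmm}, $\iota$ is locally the inclusion of a toric component of $\{u=0\}$. By~(1), this component has the form $B_1\times V$. An element of $K$ at a point in the image of $\iota$ is the identity on the curve in~$Y_0$, since all its components are high. It thus preserves each tail and is a tuple of elements of the groups $K$ of the~$A_j$. Conversely, every such tuple glues to an element of~$K$. This proves~(3).
\end{proof}

\section{Proof of Theorem~\ref{mirror_thm}}
\label{proof_sec}

We use the degeneration of Section~\ref{scaled_sec} to express the series~\eqref{Z_e} as derivatives of the Gromov-Witten graph potential. We then apply Givental's factorization of this potential.

\subsection{The wall-crossing formula}

Let $I=\{1,2\}$. By Lemma~\ref{split_lmm} and~\eqref{hatchart_e}, the stack $\wh\cY$ is locally the product of $B$ with an integral scheme, and $u$ depends only on the first factor. Lemma~\ref{fiber_lmm} therefore lifts to an equality of cycles on~$\wh\cY$:
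\begin{equation}\label{div_e}
{\rm div}(u)=\sum\frac1{\ell!}\,\wh\iota_*[\wh{\mathsf D}]-[\wh Y],\qquad
\wh{\mathsf D}=Y_0\times_{(C\times P)^\ell}\prod_{j=1}^\ell\wh A_j\,.
\end{equation}
The universal cluster over $\wh\cY$ pulls back to the universal clusters over $\wh Y$ and~$\wh{\mathsf D}$. The stack $\wh Y$ is the algebraic space used in Section~\ref{inv_sec}, while the factor $Y_0$ is not modified.

Let $\cM\subset\cY$, $M_0\subset Y_0$, and $M_j\subset A_j$ be the substacks of maps to~$X$. Each has the obstruction bundle $\pi_*f^*N$ and carries the Euler datum of its colored points. The morphism $\wh\cM\to|M|$ is proper. The obstruction bundle of a glued curve is the fiber product of the obstruction bundles of its pieces over the fibers of $N$ at the nodes. On a tail, the evaluation map $\pi_*f^*N\to\ev_\bullet^*N$ is surjective, because $N$ is globally generated.

Lemma~\ref{glue_lmm} thus applies with $\bP=(C\times P)^\ell$, $\bX=(C\times X)^\ell$, $W_0=Y_0$, and $W_1=\prod A_j$. Taking the virtual pullback of~\eqref{div_e}, we obtain
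\begin{equation}\label{wall_e}
[\wh M]^\vir=\sum\frac1{\ell!}\,\wh\iota_*\Delta^!\bigg([M_0]^\vir\times\prod_{j=1}^\ell[\wh M_j]^\vir\bigg)
\end{equation}
in the Chow group of~$\wh\cM$.

All insertions in~\eqref{Zdfn_e} are defined on~$\wh\cM$. The Euler datum of a glued curve is the direct sum of the data of its pieces. By Lemma~\ref{euler_lmm},
\begin{equation}\label{esplit_e}
\wh\iota^{\,*}\,\wh\E=\E_0\cdot\wh\E_1\cdots\wh\E_\ell\,,
\end{equation}
where $\wh\E_j$ is the class on $\wh M_j$ and $\E_0$ is the ordinary localized Euler class on~$M_0$. Since each tail lies over a single point of~$C$,
\begin{equation}\label{Osplit_e}
\wh\iota^{\,*}\Omega_D=\Omega_D|_{M_0}+\sum_{j=1}^\ell(D\cdot\beta_j)\,\ev_{\bullet_j}^*[0],\qquad
\wh\iota^{\,*}\Omega_c=\Omega_c|_{M_0}+\sum_{j=1}^\ell m_{j,c}\,\ev_{\bullet_j}^*[0].
\end{equation}
Here $\beta_j$ is the class of the $j$-th tail and $m_{j,c}$ is the number of its points of color~$c$.

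\subsection{The mirror map}

Let $A_J^\circ(d,\m)$ be the space of scaled tails defined with $C$ replaced by a point and $TC$ by the standard representation of~$\C^*$. Denote the equivariant parameter by~$z$. The stack $A_J(d,\m)$ is the bundle over $C$ with fiber $A_J^\circ(d,\m)$ associated to the frame bundle of~$TC$.

Let $\wh M_J^\circ(d,\m)$ be the corresponding space of clusters of maps to~$X$. Its virtual class is $\C^*$-equivariant. So is its class~$\wh\E$, since an admissible pair can be pulled back from the substack of maps to $X$ in $T_J(d,\m)$, on which $\C^*$ acts trivially. Using equivariant pushforward to $H^*(X)[z]$, we define
\begin{equation}\label{kappa_e}
\begin{split}
\kappa(z)&=\sum_ct_c\gamma_c+\sum_{d,\m}t^\m\,
\ev_{\bullet*}\Big(Q^\beta\,\wh\E\cap\big[\wh M^\circ_\emptyset(d,\m)\big]^\vir\Big),\\
\rho(z)\phi&=\phi+\sum_{d,\m}t^\m\,
\ev_{\bullet*}\Big(Q^\beta\,\ev_1^*\phi\cdot\wh\E\cap\big[\wh M^\circ_{\{1\}}(d,\m)\big]^\vir\Big).
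\end{split}
\end{equation}
These series do not depend on~$k$. The corresponding pushforwards from $\wh M_j$ to $C\times X$ are obtained by substituting $z=c_1(TC)$.

In the first sum in~\eqref{kappa_e}, $d>0$ or $|\m|\ge2$. In the second, $(d,\m)\ne0$. This gives the congruences in Theorem~\ref{mirror_thm}. The class $\wh\E\cap[\wh M_J^\circ(d,\m)]^\vir$ has complex dimension
$$\dim X-1+|J|+c_1(X)\cdot\beta+\sum_cm_c(1-|\gamma_c|).$$
Thus $\kappa$ and $\rho$ are homogeneous of degrees $1$ and~$0$.

\subsection{Summing the contributions}

Let $G_m(\beta)\to\P^k$ be the usual graph space of stable maps to the fibers of $C\times X$, of degree $(1,\beta)$, with $m$ ordered marked points. The \textsf{graph potential} is
$$\Phi(\eta)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,
\varpi_*\big(\ev_1^*\eta\cdots\ev_m^*\eta\cap[G_m(\beta)]^\vir\big),
\qquad\eta\in H^*(C)\otimes H.$$
It is the reduction modulo $\hb^{k+1}$ of the $\C^*$-equivariant graph potential of $\P^1\times X$, whose coefficients are polynomials in~$\hb$. We use the same notation for the latter. By virtual localization \cite{Gi,GP},
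\begin{equation}\label{loc_e}
\Phi(\eta)=\big(J(\eta|_0,\hb),J(\eta|_\infty,-\hb)\big).
\end{equation}

Let
$$\eta=\kappa(c_1(TC)),\qquad
\eta_1=[0]\cdot\rho(c_1(TC))\phi_a,\qquad
\eta_2=[\infty]\cdot\rho(c_1(TC))\phi_b\,.$$
We substitute \eqref{wall_e} and \eqref{esplit_e} into~\eqref{Zdfn_e} and push each term forward to the graph space underlying~$M_0$.
\begin{enumerate}[label=(\roman*)]
\item Integrating $\E_0$ over the vectors in $\C^n$ inserts $\gamma_c$ at each point of color~$c$. The quotient by permutations contributes $1/\prod_cm_{0,c}!$.
\item A tail containing neither of the points $1$ and $2$ inserts a term of the second sum in the formula for $\kappa$ at~$\bullet_j$. With the factors $1/\ell!$, these insertions and those in (i) add up to the argument $\eta$ of~$\Phi$.
\item The point $1$ lies either on the curve in $M_0$ or on a tail. If that tail does not contain the point~$2$, the two cases add up to a single insertion of~$\eta_1$. Similarly, the point~$2$ gives a single insertion of~$\eta_2$.
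\item A tail containing both points contributes zero, since $[0]\cdot[\infty]=0$.
\end{enumerate}
We conclude that
\begin{equation}\label{Z2_e}
Z_{ab}=(\pa_{\eta_1}\pa_{\eta_2}\Phi)(\eta).
\end{equation}

We next insert $\Omega_D$ and use~\eqref{Osplit_e}. The usual virtual class is compatible with forgetting a marked point, so $\Omega_D|_{M_0}$ has the effect of one more insertion of~$[0]D$. The remaining terms multiply the contribution of one tail by $(D\cdot\beta_j)[0]$, and so they apply $[0]\theta_D$ to this contribution. They vanish on the tail containing the point~$2$. Thus
\begin{equation}\label{Z3D_e}
Z_{ab;D}=\big(\pa_{[0](D+\theta_D\eta)}\pa_{\eta_1}\pa_{\eta_2}\Phi\big)(\eta)
+\big(\pa_{[0]\theta_D\eta_1}\pa_{\eta_2}\Phi\big)(\eta).
\end{equation}
In the same way, $\Omega_c|_{M_0}$ multiplies one insertion $t_c\gamma_c$ by~$[0]$, and the remaining terms apply $[0]\,t_c\pa_c$ to the contribution of one tail. Thus
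\begin{equation}\label{Z3c_e}
Z_{ab;c}=\big(\pa_{[0]t_c\pa_c\eta}\pa_{\eta_1}\pa_{\eta_2}\Phi\big)(\eta)
+\big(\pa_{[0]t_c\pa_c\eta_1}\pa_{\eta_2}\Phi\big)(\eta).
\end{equation}

The right-hand sides of \eqref{Z2_e}--\eqref{Z3c_e} are reductions of equivariant integrals, which lie in $R_\Q$ and do not depend on~$k$. We evaluate them by~\eqref{loc_e}. The restrictions to $(0,\infty)$ of the classes $[0]$, $[\infty]$, and $\eta$ are
$$(\hb,0),\qquad(0,-\hb),\qquad\big(\kappa(\hb),\kappa(-\hb)\big),$$
respectively. Since $S\phi=\hb\pa_\phi J$, the right-hand side of \eqref{Z2_e} becomes $\lr{I_a,I_b}$. The additional derivatives in \eqref{Z3D_e} and \eqref{Z3c_e} act only on the first factor in~\eqref{loc_e}. By the chain rule, \eqref{Z3c_e} becomes $\lr{\hb\,t_c\pa_cI_a,I_b}$. By the chain rule and the second identity in~\eqref{S_e}, \eqref{Z3D_e} becomes $\lr{(\hb\theta_D+D)I_a,I_b}$. This completes the proof of Theorem~\ref{mirror_thm}.

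\end{document}
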